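\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title[Typical self-affine measures]{Dimension and absolute continuity of typical self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every tuple of contracting $d\times d$ matrices, the Hausdorff dimension of the associated self-affine set equals the affinity dimension, and the set has positive Lebesgue measure if the absolute values of the determinants add up to more than one. Thus the bound $1/2$ on the norms in Falconer's theorem is unnecessary for typical matrices, in every dimension. The corresponding results for self-affine measures hold for almost every dilate of any Zariski dense tuple.
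\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Lambda$ be a finite set with at least two elements, let $\bT=(T_j)_{j\in\Lambda}$ be invertible $d\times d$ matrices of norm less than $1$, and let $\ba=(a_j)_{j\in\Lambda}$ be vectors in $\R^d$. The \emph{self-affine set} $K_{\bT,\ba}$ is the nonempty compact set satisfying $K=\bigcup_j(T_jK+a_j)$. The basic problem about these sets is to find their dimension, and to decide when their Lebesgue measure $\cL(K)$ is positive.

The expected answer goes back to Falconer \cite{Fa}. Write $\theta_1(A)\ge\dots\ge\theta_d(A)$ for the singular values of a matrix $A$, and put $\varphi^s(A)=\theta_1\cdots\theta_k\theta_{k+1}^{s-k}$ for $k\le s\le k+1\le d$. For a word $w=w_0\dots w_{n-1}$ let $T_w=T_{w_0}\cdots T_{w_{n-1}}$. The \emph{affinity dimension}, which we truncate at $d$, is
\[
s(\bT)=\sup\Big\{s\in[0,d]:\ \sum_{n\ge1}\sum_{w\in\Lambda^n}\varphi^s(T_w)=\infty\Big\}.
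\]
It always bounds the upper box dimension of $K_{\bT,\ba}$ from above. In the other direction there is the following classical result, first proved with $1/3$ in place of $1/2$.

\begin{thm}[{\cite{Fa,So98}; see also \cite{JPS}}]\label{thm:falconer}
Suppose that $\|T_j\|<1/2$ for all $j$. Then $\dim_HK_{\bT,\ba}=s(\bT)$ for almost all $\ba$. If $\sum_j|\det T_j|>1$, then $\cL(K_{\bT,\ba})>0$ for almost all $\ba$.
\end{thm}

The bound on the norms provides transversality, and for fixed matrices it cannot be relaxed \cite{PU,Ed}. Whether it can be dropped for \emph{typical} matrices is a long-standing question. In the plane, the dimension part follows from the theorem of Hochman and Rapaport \cite{HR}, which builds on \cite{BHR}; see \cite[\S4.6]{CSWZ} for more recent planar work. For $d=3$ the dimension formula is known under the strong open set condition \cite{Ra1,MS}. In arbitrary dimension it is known for diagonal matrices \cite{Ra2}, and for typical matrices under separation assumptions and restrictions on the singular values \cite{BKK}. Positive measure has been obtained beyond the range of transversality for typical systems of similarities \cite{SS,SSS,SoSp,So25}, and for randomly perturbed affine systems \cite{JPS}. Our first result answers the question in all dimensions.

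\begin{mainthm}\label{thm:A}
Let $d\ge1$, and fix pairwise distinct vectors $a_j\in\R^d$. For Lebesgue almost every tuple $\bT$ with $\max_j\|T_j\|<1$,
\[
\dim_HK_{\bT,\ba}=\dim_BK_{\bT,\ba}=s(\bT),
\]
and $\cL(K_{\bT,\ba})>0$ if $\sum_j|\det T_j|>1$.
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item To our knowledge, both conclusions are new for every $d\ge3$. No separation of the pieces is assumed.
\item The second part of Theorem \ref{thm:falconer} is vacuous unless $\#\Lambda>2^d$. Theorem \ref{thm:A} gives sets of positive measure already for two maps.
\end{enumerate}
\end{rems}

Theorem \ref{thm:A} is a consequence of a result about measures, in which only one real parameter varies. Let $p=(p_j)$ be a probability vector with positive entries and entropy $h=-\sum p_j\log p_j$. Let $m=p^{\N}$ be the Bernoulli measure on $\Sigma=\Lambda^{\N}$, and write $u|n=u_0\dots u_{n-1}$. For $t\in(0,1)$, the self-affine measure $\mu_t$ of the maps $x\mapsto tT_jx+a_j$ is the image of $m$ under
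\[
\pi_t(u)=\sum_{n\ge0}t^nT_{u|n}a_{u_n}.
\]
The Lyapunov exponents $0<\chi_1(t)\le\dots\le\chi_d(t)$ are the almost sure limits of $-\frac1n\log\theta_l(t^nT_{u|n})$. The \emph{Lyapunov dimension} is
\[
s(t\bT,p)=k+\frac{h-\chi_1(t)-\dots-\chi_k(t)}{\chi_{k+1}(t)},
\]
where $k$ is the largest integer with $\chi_1(t)+\dots+\chi_k(t)\le h$, if $k<d$. If $k=d$ we set $s(t\bT,p)=d$. We call $t$ \emph{supercritical} if $h>\chi_1(t)+\dots+\chi_d(t)$. Finally, we say that $\bT$ is \emph{Zariski dense} if the Zariski closure of the group generated by the $T_j$ contains $SL_d(\R)$.

\begin{mainthm}\label{thm:B}
Let $\bT$ be Zariski dense with $\max_j\|T_j\|\le1$, let the $a_j$ be pairwise distinct, and fix $p$. For almost every $t\in(0,1)$ the following hold.
\begin{enumerate}
\item[\rm(i)] $\dim\mu_t=s(t\bT,p)$.
\item[\rm(ii)] If $t$ is supercritical, then $\mu_t$ is absolutely continuous.
\item[\rm(iii)] $\dim_HK_{t\bT,\ba}=s(t\bT)$, and $\cL(K_{t\bT,\ba})>0$ if $t^d\sum_j|\det T_j|>1$.
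\end{enumerate}
\end{mainthm}

\begin{rems}
\begin{enumerate}
\item Self-affine measures are exact dimensional \cite{Fe}, so $\dim\mu_t$ is unambiguous.
\item The threshold in (ii) is sharp: by (i), $\mu_t$ is singular for almost every $t$ that is not supercritical.
\item Parts (i) and (ii) also hold for almost every tuple of contracting matrices, by the argument that gives Theorem \ref{thm:A}.
\end{enumerate}
\end{rems}

Our plan has a loose parallel in the work of Shmerkin and Solomyak \cite{SS} on complex Bernoulli convolutions. They do without transversality by splitting the measure into two factors. The first has full dimension, so that estimates involving it lose only a subexponential amount; here the parameter enters through the fact that power series vanish to finite order. The second is made from the entropy that is left over, and it yields an exponential gain, in the form of Fourier decay.

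When the $T_j$ differ, $\mu_t$ is not a convolution. We split $m$ instead into its image $\mu_t$ and its conditional measures on the fibres of $\pi_t$, where the leftover entropy lives. The dimension of the image bounds the number of cylinders through a typical point, up to a subexponential factor. If the curves $t\mapsto\pi_t(u)$ in a typical fibre were tangent to one another, then the finite order of their contact would give an exponential gain in this count. That is impossible, and we obtain the following substitute for transversality. Primes denote derivatives in $t$.

\begin{mainthm}\label{thm:C}
In the setting of Theorem \ref{thm:B}, for almost every supercritical $t$ and $\mu_t$-almost every $x$, the law of the velocity $\pi_t'(u)$ conditioned on $\pi_t(u)=x$ is not carried by an affine hyperplane.
\end{mainthm}

The same count, applied to successive projections of $\mu_t$, proves the dimension formula. A theorem of De Philippis and Rindler \cite{DR} then takes over the role of Fourier decay, and turns Theorem \ref{thm:C} into absolute continuity.

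We rely on Feng's Ledrappier--Young formula \cite{Fe}, which extends \cite{BK}. Combining such a formula with a projection argument goes back to Ledrappier \cite{Le}, and counting tangent curves to prove absolute continuity goes back to Tsujii \cite{Ts}. Directions that are constant along fibres also play a part in \cite{HR}, and the span of the velocities is closely related to the decomposability bundle of Alberti and Marchese \cite{AM}. Section \ref{sec:further} contains two further results and some open questions.

\section{Counting along fibres: Proofs of Theorems \ref{thm:B}(i) and \ref{thm:C}}\label{sec:count}

We will need to apply Theorem \ref{thm:B}(i) to iterates of the system. In this section we therefore allow maps
\[
f_j^t(x)=t^bT_jx+a_j(t),
\]
where $b\ge1$ is an integer, the $a_j$ are polynomials, and $\bT$ is Zariski dense with $\|T_j\|\le1$. The objects $\pi_t,\mu_t,\chi_l(t)$ refer to these maps, and $f_w^t=f_{w_0}^t\circ\dots\circ f_{w_{n-1}}^t$. The function
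\[
F_{u,v}(t)=\pi_t(u)-\pi_t(v)
\]
is a power series converging in the unit disc. We assume the following.
\begin{enumerate}
\item[(N)] There is a countable set $\mathcal Z\subset\R^d\setminus\{0\}$ such that, whenever $u\ne v$, some Taylor coefficient of $F_{u,v}$ at $0$ lies in $\mathcal Z$.
\end{enumerate}
In the setting of Theorem \ref{thm:B}, one can take $\mathcal Z=\{T_w(a_j-a_k):j\ne k\}$, where $w$ runs over all finite words, by looking at the first place where $u$ and $v$ differ.

Both hypotheses survive the replacement of $\Lambda$ by $\Lambda^b$. Indeed, the functions $F_{u,v}$ do not change. Moreover, the $T_w$ with $w\in\Lambda^b$ generate a normal subgroup of finite index in the group generated by the $T_j$, so its Zariski closure still contains $SL_d(\R)$.

\subsection{Oseledets spaces and the Ledrappier--Young formula}

Let $\Omega=\Lambda^{\mathbb Z}$, with the measure $\PP=p^{\mathbb Z}$. We write its points as $\omega=(\alpha,u)$, where $\alpha$ is the past and $u\in\Sigma$ is the future. The shift is $\sigma(\alpha,u)=(\alpha u_0,\sigma u)$.

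Zariski density implies that the $T_j$, and also their inverses, act strongly irreducibly and proximally on each $\bigwedge^k\R^d$, and that $\chi_1(t)<\dots<\chi_d(t)$; see \cite{GM,BQ}. Oseledets' theorem for the cocycle $T_{u_0}^{-1}$ gives a splitting into lines
\[
\R^d=L_1(\omega)\oplus\dots\oplus L_d(\omega),\qquad L_l(\omega)=T_{u_0}L_l(\sigma\omega).
\]
The splitting does not depend on $t$, and $(t^{bn}T_{u|n})^{-1}$ expands $L_l(\omega)$ by $e^{(\chi_l(t)+o(1))n}$. The space $E_i(u)=\bigoplus_{l\le i}L_l$ depends only on the future, and $V_i(\alpha)=\bigoplus_{l>i}L_l$ depends only on the past. For $1\le i\le d$, let $\xi_i(\omega)$ be a unit normal to the hyperplane
\[
Y_i(\omega)=E_{i-1}(u)\oplus V_i(\alpha)=\bigoplus_{l\ne i}L_l(\omega).
\]
By Oseledets' theorem for the dual cocycle, almost surely
\begin{equation}\label{eq:dual}
|(t^{bn}T_{u|n})^*\xi_i(\omega)|=e^{-(\chi_i(t)+o(1))n}.
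\end{equation}

The laws of $E_i$ and $V_i$ are stationary for the matrices $T_j$ and $T_j^{-1}$, respectively. For a strongly irreducible action, stationary measures on projective space give no mass to hyperplanes \cite[Chapter III]{BL}. Applied to exterior powers, this gives:
\begin{enumerate}
\item[(G)] Each of $E_i$ and $V_i$ almost surely has trivial intersection with any fixed subspace of complementary dimension.
\end{enumerate}

\begin{lemma}\label{lem:general}
For each $i$, almost surely $Y_i(\omega)\cap\mathcal Z=\emptyset$.
\end{lemma}

\begin{proof}
Fix $z\in\mathcal Z$. By (G), almost surely $z\notin E_{i-1}(u)$, so $E_{i-1}(u)+\R z$ has dimension $i$. Since $\alpha$ is independent of $u$, (G) shows that this space almost surely meets $V_i(\alpha)$ trivially. Then $z\notin E_{i-1}(u)+V_i(\alpha)$.
\end{proof}

Fix $i$, and let $P_\alpha$ be the orthogonal projection onto $V_i(\alpha)^\perp$, a space of dimension $i$. Disintegrate $dt\times\PP$ over the map $(t,\alpha,u)\mapsto(t,\alpha,P_\alpha\pi_t(u))$. This gives probability measures $m_{t,\omega}$ on $\Sigma$, depending measurably on $(t,\omega)$ and only through this map. They are the conditional measures of $m$ on the closed fibres
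\[
\{v\in\Sigma:\ F_{u,v}(t)\in V_i(\alpha)\}.
\]
We suppress the index $i$ in $P_\alpha$ and $m_{t,\omega}$. Writing $[w]$ for cylinder sets, put
\[
H_0=h,\qquad H_i(t)=-\int\log m_{t,\omega}[u_0]\,d\PP(\omega),\qquad
\gamma_i(t)=\frac{H_{i-1}(t)-H_i(t)}{\chi_i(t)}.
\]
The fibres shrink as $i$ grows, so $H_0\ge H_1\ge\dots\ge H_d\ge0$. We use the following special case of \cite[Theorems 1.3 and 1.4]{Fe}.

\begin{thm}[Feng]\label{thm:LY}
For each $i$ and almost every $\alpha$, the measure $P_\alpha\mu_t$ is exact dimensional, with dimension $\gamma_1(t)+\dots+\gamma_i(t)$. In particular, $\dim\mu_t=\gamma_1(t)+\dots+\gamma_d(t)$.
\end{thm}

We have $F_{jv,jv'}(t)=t^bT_jF_{v,v'}(t)$ and $V_i(\alpha)=T_jV_i(\alpha j)$. So the shift carries the fibres for $\alpha$, intersected with $[j]$, to the fibres for $\alpha j$. It also carries $m|_{[j]}$ to $p_jm$. By uniqueness of disintegration, almost everywhere
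\begin{equation}\label{eq:shift}
m_{t,\sigma\omega}=\frac{\sigma(m_{t,\omega}|_{[u_0]})}{m_{t,\omega}[u_0]}.
\end{equation}
Hence $m_{t,\omega}[u|n]=\prod_{k<n}m_{t,\sigma^k\omega}[u_k]$, and the ergodic theorem gives
\begin{equation}\label{eq:SMB}
-\tfrac1n\log m_{t,\omega}[u|n]\to H_i(t)\quad\text{almost everywhere.}
\end{equation}

\subsection{The order of contact}

Keep $i$ fixed. For $r\ge0$, let $W_r(t,\omega)$ be the span of $V_i(\alpha)$ and the vectors
\[
F_{v,v'}^{(k)}(t),\qquad 0\le k\le r,\quad v,v'\in\supp m_{t,\omega}.
\]
Note that $W_0=V_i$. These spaces are measurable in $(t,\omega)$: one obtains $W_r$ by adding to $V_i$ the ranges of the covariance matrices of $\pi_t^{(k)}$ under $m_{t,\omega}$. The next lemma shows that they depend on $t$ only through finitely many choices.

\begin{lemma}\label{lem:W}
For almost every $t$ there are sets $J_r(t)\subset\{1,\dots,d\}$, increasing with $r$, such that
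\[
W_r(t,\omega)=\bigoplus_{l\in J_r(t)}L_l(\omega)\quad\text{for almost all }\omega.
\]
If $H_i(t)>0$, then $i\in J_r(t)$ for some $r$.
\end{lemma}

\begin{proof}
By \eqref{eq:shift}, if $v,v'\in\supp m_{t,\sigma\omega}$, then $u_0v,u_0v'\in\supp m_{t,\omega}$. Since $t\ne0$, the derivatives of order at most $r$ of $t^bF_{v,v'}$ span the same space as those of $F_{v,v'}$. Therefore
\[
T_{u_0}W_r(t,\sigma\omega)\subset W_r(t,\omega).
\]
The two sides have the same average dimension, so they are equal almost everywhere. Apply Oseledets' theorem to this invariant subbundle. Each of its Oseledets spaces lies in one of the lines $L_l$, and this proves the first claim.

Suppose that $H_i(t)>0$. Then, with positive probability, $\supp m_{t,\omega}$ contains $u$ and some $v\ne u$. If $i\notin J_r(t)$ for all $r$, then all derivatives of $F_{u,v}$ at $t$ lie in $Y_i(\omega)$. By analyticity, so do all of its Taylor coefficients at $0$. This contradicts (N) and Lemma \ref{lem:general}.
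\end{proof}

When $H_i(t)>0$, let $r_i(t)\ge1$ be the least $r$ with $i\in J_r(t)$. The heart of the paper is the following statement.

\begin{prop}\label{prop:main}
For almost every $t$ such that $\gamma_1(t)=\dots=\gamma_{i-1}(t)=1$ and $H_i(t)>0$, we have $\gamma_i(t)=1$ and $r_i(t)=1$.
\end{prop}

We deduce the two theorems before proving it.

\begin{proof}[Proof of Theorem \ref{thm:B}(i)]
Let $k\in\{0,\dots,d\}$ be the largest index with $H_k(t)>0$. For almost every $t$, Proposition \ref{prop:main} and induction give $\gamma_1=\dots=\gamma_k=1$. Thus $H_k=h-\chi_1-\dots-\chi_k$.

If $k=d$, then $t$ is supercritical and $\dim\mu_t=d$. If $k<d$, then $\gamma_{k+1}=H_k/\chi_{k+1}$, and the later $\gamma_l$ vanish. Also $\gamma_{k+1}\le1$, by Theorem \ref{thm:LY} with $i=k+1$. So in this case $t$ is not supercritical, and $\sum_l\gamma_l$ is the Lyapunov dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
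Take $i=d$, so that $V_d=\{0\}$ and $P_\alpha$ is the identity. The previous proof shows that, for almost every supercritical $t$, Proposition \ref{prop:main} applies and gives $r_d(t)=1$. Hence, almost surely,
\[
W_1(t,\omega)\supset L_d(\omega)=V_{d-1}(\alpha).
\]
For $i=d$, the measure $m_{t,\omega}$ and the space $W_1(t,\omega)$ depend only on $(t,u)$. By independence and (G), a proper subspace determined by $u$ almost surely fails to contain the line $V_{d-1}(\alpha)$. So $W_1(t,\omega)=\R^d$. This says that the differences of the velocities over $\supp m_{t,\omega}$ span $\R^d$, as claimed.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Suppose that the proposition fails. Then there are a compact interval $I\subset(0,1)$, an integer $r\ge1$, a number $\kappa>0$ and a set $S_0\subset I$ of positive measure with the following properties. For all $t\in S_0$:
\begin{itemize}
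\item the hypotheses of the proposition hold, $r_i(t)=r$, and $J_{r-1}(t)$ is a fixed set $J$;
\item either $r\ge2$, or $r=1$ and $\gamma_i(t)\le1-\kappa$;
\item $\chi_i(t)-\max\{\chi_{i-1}(t),\chi_i(t)/2\}\ge2\kappa$, where $\chi_0=0$.
\end{itemize}
Write $Y=Y_i$, $\xi=\xi_i$ and $W(\omega)=\bigoplus_{l\in J}L_l(\omega)$. The space $W(\omega)$ does not depend on $t$. Since $i\notin J$, it is contained in $Y(\omega)$.

Let $0<\e<\kappa$. Choose $S\subset S_0$ of positive measure on which each of $b\log t$, $H_i(t)$ and $\gamma_i(t)$ varies by at most $\e$. Fix $t_*\in S$. From now on $\chi_l,H_l,\gamma_i$ denote the values at $t_*$, and $A_w=t_*^{bn}T_w$ for $w\in\Lambda^n$. We write $X\lessapprox X'$ if $X\le e^{C\e n}X'$ for all large $n$, where $C$ does not depend on $\e$ or $n$.

Let $B$ be the closed unit ball of $\R^d$. By Leibniz' rule there is $M\ge1$ such that, for $t\in I$, $k\le r+1$, $w\in\Lambda^n$ and $v,v'\in[w]$,
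\begin{equation}\label{eq:tail}
|\pi_t^{(k)}(v)|\le M,\qquad F_{v,v'}^{(k)}(t)\in Mn^kt^{bn}T_wB.
\end{equation}

Let $\mathcal W_n$ be the set of $w\in\Lambda^n$ such that $m[w]\ge e^{-(h+\e)n}$ and $\theta_l(A_w)\le e^{-(\chi_l-\e)n}$ for all $l$. Clearly $\#\mathcal W_n\le e^{(h+\e)n}$. Given $n_0$, call $(t,\alpha,v)\in S\times\Omega$ \emph{regular} if the following hold for all $n\ge n_0$, with $w=v|n$.
\begin{enumerate}
\item[(R1)] $w\in\mathcal W_n$ and $|A_w^*\xi(\alpha,v)|\le e^{-(\chi_i-\e)n}$.
\item[(R2)] $P_\alpha A_wB$ contains every vector of $P_\alpha Y(\alpha,v)$ of length at most $e^{-(\chi_{i-1}+\e)n}$.
\item[(R3)] $m_{t,(\alpha,v)}[w]\le e^{-(H_i-2\e)n}$.
\item[(R4)] $P_\alpha\mu_t$ gives mass at most $\rho^{\,i-1+\gamma_i-2\e}$ to the ball of radius $\rho$ about $P_\alpha\pi_t(v)$, for all $\rho\le1/n_0$.
\end{enumerate}
Almost every point is regular once $n_0$ is large. For (R1), (R3) and (R4) this follows from the definition of $h$ and $\chi_l$, from \eqref{eq:dual} and \eqref{eq:SMB}, and from Theorem \ref{thm:LY}. For (R2), note that $P_\alpha$ maps $E_{i-1}(v)$ isomorphically onto $P_\alpha Y(\alpha,v)$, and that $A_w^{-1}$ has norm at most $e^{(\chi_{i-1}+o(1))n}$ on $E_{i-1}(v)$.

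Let $t\in S$ and $\omega=(\alpha,u)$. Call $v\in\Sigma$ a \emph{partner} of $(t,\omega)$ if $(t,\alpha,v)$ is regular and
\begin{enumerate}
\item[(P1)] $P_\alpha F_{u,v}(t)=0$;
\item[(P2)] $F_{u,v}^{(k)}(t)\in W(\omega)$ for $0\le k<r$, and $W(\omega)\subset Y(\alpha,v)$;
\item[(P3)] $|\langle\xi(\alpha,v),F_{u,v}^{(r)}(t)\rangle|\ge1/n_0$.
\end{enumerate}
Let $\mathcal G$ be the set of regular $(t,\omega)$ whose partners have $m_{t,\omega}$-measure at least $1/n_0$.

\begin{lemma}\label{lem:partners}
If $n_0$ is large enough, then $\mathcal G$ has positive measure.
\end{lemma}

\begin{proof}
Choose $(t,\alpha,u)\in S\times\Omega$ at random, and then choose $v$ according to $m_{t,\omega}$. The joint law is symmetric in $u$ and $v$. Almost surely (P1) holds, $u$ and $v$ lie in $\supp m_{t,\omega}$, and $m_{t,(\alpha,v)}=m_{t,\omega}$. Hence
\[
W(\omega)=W_{r-1}(t,\omega)=W_{r-1}(t,(\alpha,v))=W(\alpha,v)\subset Y(\alpha,v),
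\]
which gives (P2).

Since $i\in J_r(t)\setminus J_{r-1}(t)$, the vector $\xi(\alpha,v)$ is orthogonal to $W_{r-1}(t,(\alpha,v))$ but not to $W_r(t,(\alpha,v))$. So the continuous function $u'\mapsto\langle\xi(\alpha,v),\pi_t^{(r)}(u')\rangle$ is not constant on $\supp m_{t,(\alpha,v)}$. Given $(t,\alpha,v)$, the law of $u$ is $m_{t,(\alpha,v)}$. Therefore the left side of (P3) is nonzero with positive probability. Now let $n_0\to\infty$.
\end{proof}

Fix such an $n_0$. Let $\mathcal S_n(t,\omega)$ be the set of $w\in\Lambda^n$ for which the partners of $(t,\omega)$ in $[w]$ have positive $m_{t,\omega}$-measure. By (P1) and (R3),
\begin{equation}\label{eq:lower}
e^{H_in}\lessapprox\#\mathcal S_n(t,\omega)\qquad\text{for }(t,\omega)\in\mathcal G.
\end{equation}
We will let $t$ range over an interval of radius $\delta$, and look at $P_\alpha\mu_t$ at scale $\rho$, where
\[
\delta=e^{-(\chi_i-\kappa)n},\qquad
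\rho=\begin{cases}\delta&\text{if }r=1,\\ e^{-\chi_in}&\text{if }r\ge2.\end{cases}
\]
By the choice of $\kappa$, we have $\delta\le e^{-(\chi_{i-1}+\kappa)n}$ and $\delta^2\le e^{-\chi_in}$. First we show that each word is used by few parameters.

\begin{lemma}\label{lem:few}
Fix $\omega$ and $w\in\Lambda^n$. Suppose that $t_1,t_2\in S$, that $|t_1-t_2|\le2\delta$, and that $w\in\mathcal S_n(t_1,\omega)\cap\mathcal S_n(t_2,\omega)$. Then $|t_1-t_2|\lessapprox e^{-\chi_in}$.
\end{lemma}

\begin{proof}
Let $v_1,v_2\in[w]$ be partners of $(t_1,\omega)$ and $(t_2,\omega)$, respectively. Put $\zeta=\xi(\alpha,v_1)$ and
\[
g(t)=\langle\zeta,F_{u,v_1}^{(r-1)}(t)\rangle.
\]
By (P2) for $v_1$, the vector $\zeta$ is orthogonal to $W(\omega)$, and $g(t_1)=0$. By (P3) and \eqref{eq:tail}, $|g'(t_1)|\ge1/n_0$ and $|g''|\le2M$ on $I$. So for large $n$,
\[
|g(t_2)|\ge|t_2-t_1|/(2n_0).
\]
On the other hand, $F_{u,v_1}=F_{u,v_2}+F_{v_2,v_1}$, and $F_{u,v_2}^{(r-1)}(t_2)\in W(\omega)$ by (P2) for $v_2$. Using \eqref{eq:tail} and (R1), we get
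\[
|g(t_2)|=|\langle\zeta,F_{v_2,v_1}^{(r-1)}(t_2)\rangle|\le Mn^{r-1}e^{\e n}|A_w^*\zeta|\lessapprox e^{-\chi_in}.\qedhere
\]
\end{proof}

Next we show that the words used near a parameter $t_0$ can all be detected at $t_0$. For $t_0\in S$ and $w\in\mathcal W_n$, define the thickened cylinder
\[
Q_w(t_0,\alpha)=P_\alpha\big(f_w^{t_0}(0)+e^{2\e n}A_wB+2M\rho B\big).
\]
Let $N_n(t_0,\omega)$ be the number of $w\in\mathcal W_n$ with $P_\alpha\pi_{t_0}(u)\in Q_w(t_0,\alpha)$.

\begin{lemma}\label{lem:persist}
Let $n$ be large, and let $t,t_0\in S$ with $|t-t_0|\le\delta$. Then every $w\in\mathcal S_n(t,\omega)$ is counted by $N_n(t_0,\omega)$.
\end{lemma}

\begin{proof}
Let $v\in[w]$ be a partner of $(t,\omega)$, and write $F=F_{u,v}$. Then $w\in\mathcal W_n$ by (R1), and
\[
\pi_{t_0}(u)=\pi_{t_0}(v)+F(t_0)\in f_w^{t_0}(0)+Me^{\e n}A_wB+F(t_0).
\]
If $r=1$, then (P1) and \eqref{eq:tail} give $|P_\alpha F(t_0)|\le2M\delta=2M\rho$, and we are done.

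If $r\ge2$, then $P_\alpha F(t_0)$ differs from $y=(t_0-t)P_\alpha F'(t)$ by at most $M\delta^2\le M\rho$. By (P2), $y\in P_\alpha Y(\alpha,v)$. Moreover, $|y|\le2M\delta\le e^{-(\chi_{i-1}+\e)n}$ for large $n$. So $y\in P_\alpha A_wB$ by (R2), and the claim follows.
\end{proof}

The dimension of $P_\alpha\mu_t$ enters through the next estimate.

\begin{lemma}\label{lem:upper}
$\displaystyle\int_{\mathcal G}N_n(t_0,\omega)\,dt_0\,d\PP(\omega)\lessapprox e^{H_{i-1}n}\rho^{\gamma_i}$.
\end{lemma}

\begin{proof}
Fix $t_0$ and $\alpha$, and let $w\in\mathcal W_n$. The set $P_\alpha A_wB$ is an ellipsoid in an $i$-dimensional space, and its $l$-th semiaxis is at most $\theta_l(A_w)$. Since $e^{-\chi_in}\le\rho\le e^{-\chi_{i-1}n}$, we can cover $Q_w(t_0,\alpha)$ by
\[
\lessapprox\rho^{-(i-1)}e^{-(\chi_1+\dots+\chi_{i-1})n}
\]
balls of radius $\rho$. Consider the set of $u$ such that $(t_0,\alpha,u)$ is regular and $P_\alpha\pi_{t_0}(u)$ lies in a given one of these balls. By (R4), its $m$-measure is at most $(2\rho)^{i-1+\gamma_i-2\e}$. Sum over the balls and over $\mathcal W_n$, and integrate in $(t_0,\alpha)$. The result follows, because $\gamma_1=\dots=\gamma_{i-1}=1$ gives $H_{i-1}=h-\chi_1-\dots-\chi_{i-1}$.
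\end{proof}

It remains to count in two ways. For $(t_0,\omega)\in\mathcal G$, let
\[
D_n(t_0,\omega)=\{t:\ (t,\omega)\in\mathcal G,\ |t-t_0|\le\delta\}.
\]
By \eqref{eq:lower} and Lemmas \ref{lem:few} and \ref{lem:persist},
\[
e^{H_in}\,\cL(D_n(t_0,\omega))\lessapprox\int_{D_n(t_0,\omega)}\#\mathcal S_n(t,\omega)\,dt\lessapprox e^{-\chi_in}N_n(t_0,\omega),
\]
uniformly on $\mathcal G$. By the Lebesgue density theorem, $\cL(D_n(t_0,\omega))/(2\delta)\to1$ almost everywhere on $\mathcal G$. Integrating over $\mathcal G$, and using Lemmas \ref{lem:partners} and \ref{lem:upper}, we obtain
\[
e^{H_in}\delta\lessapprox e^{-\chi_in}e^{H_{i-1}n}\rho^{\gamma_i}.
\]
Since $H_{i-1}-H_i=\gamma_i\chi_i$, this reads
\[
e^{\kappa n}\lessapprox(\rho e^{\chi_in})^{\gamma_i}.
\]
If $r\ge2$, the right side equals $1$, so $\kappa\le C\e$. If $r=1$, the right side is at most $e^{(1-\kappa)\kappa n}$, so $\kappa^2\le C\e$. As $\kappa$ and $C$ do not depend on $\e$, both are false for small $\e$. This proves the proposition.\qed

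\section{Absolute continuity and attractors: Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\subsection{The theorem of De Philippis and Rindler}

A \emph{normal $1$-current} in $\R^N$ is a finite $\R^N$-valued measure $Z$ whose distributional divergence is a finite measure. We write $Z=\vec Z\,|Z|$ for its polar decomposition.

\begin{thm}[{\cite[Corollary 1.12]{DR}}]\label{thm:DR}
Let $Z_1,\dots,Z_N$ be normal $1$-currents in $\R^N$, and let $\nu$ be a finite positive measure with $\nu\ll|Z_k|$ for all $k$. If $\vec Z_1,\dots,\vec Z_N$ span $\R^N$ at $\nu$-almost every point, then $\nu$ is absolutely continuous.
\end{thm}

We will apply this in the product of parameter space and $\R^d$, with currents made from the curves $t\mapsto(t,\pi_t(u))$.

\subsection{Approximating the affinity dimension}

To pass from measures to sets, we need Bernoulli measures whose Lyapunov dimension is close to the affinity dimension. A much more general result of this kind is due to Morris and Sert \cite{MS}. We prove the case we need. Put
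\[
\Theta_n(s)=\sum_{w\in\Lambda^n}\varphi^s(T_w),\qquad P(s)=\lim_{n\to\infty}\tfrac1n\log\Theta_n(s).
\]

\begin{lemma}\label{lem:approx}
Let $\bT$ be Zariski dense with $\|T_j\|\le1$, and let $0<s<d$ and $\e>0$. There are $b\in\N$ and a positive probability vector $q$ on $\Lambda^b$ with the following property. For every $t\in(0,1)$ with $P(s)+s\log t>\e$, the system $(t^bT_w)_{w\in\Lambda^b}$ with weights $q$ has Lyapunov dimension at least $s$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. We claim that there are $N\in\N$ and $c\in(0,1)$ such that, for each $0\le k\le d$, each matrix $A$ and each unit vector $x\in\bigwedge^k\R^d$,
\begin{equation}\label{eq:connect}
|{\textstyle\bigwedge^k}(AT_{w'})x|\ge c\,\|{\textstyle\bigwedge^k}A\|
\end{equation}
for all but a proportion $\eta$ of the words $w'\in\Lambda^N$.

The cases $k=0,d$ are trivial. For the others, there is a unit vector $y$ such that $|\bigwedge^kA\,x'|\ge\|\bigwedge^kA\|\,|\langle x',y\rangle|$ for all $x'$. By strong irreducibility and proximality, the law of the direction of $\bigwedge^kT_{w'}x$ converges to the stationary measure as $N\to\infty$, uniformly in $x$ \cite[Theorem III.4.3]{BL}. That measure gives no mass to hyperplanes. By compactness, it gives uniformly small mass to thin neighbourhoods of hyperplanes. So for a suitable $N$, this direction is bounded away from $y^\perp$ with probability at least $1-\eta$, uniformly in $x$ and $y$. Since $|\bigwedge^kT_{w'}x|$ is bounded below for fixed $N$, the claim follows.

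Let $b=n+N$, and let $q$ be the law of $ww'$. Here $w\in\Lambda^n$ has probability $\varphi^s(T_w)/\Theta_n(s)$, and $w'\in\Lambda^N$ is uniform and independent of $w$. There is $C=C(\bT)$ such that $|\bigwedge^kT_{ww'}x|\ge e^{-Cb}$ for all unit vectors $x$. Together with \eqref{eq:connect}, this gives
\[
\EE\log|{\textstyle\bigwedge^k}T_{ww'}x|\ge\EE\log\|{\textstyle\bigwedge^k}T_w\|+\log c-C\eta b.
\]
Apply independent blocks to a vector one after another. We see that the right side is a lower bound for the exponential growth rate, per block, of the norm of the $k$-th exterior power of the random product.

Now $\log\varphi^s$ is a convex combination of two of the functions $\log\|\bigwedge^k\cdot\|$. So the growth rate $\Phi$ of $\varphi^s$ satisfies
\[
\Phi\ge\EE\log\varphi^s(T_w)+\log c-C\eta b.
\]
The entropy $h(q)$ is at least that of $w$, which is $\log\Theta_n(s)-\EE\log\varphi^s(T_w)$. Hence
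\[
h(q)+\Phi\ge\log\Theta_n(s)+\log c-C\eta b\ge b(P(s)-\e),
\]
if we take first $\eta$ small and then $n$ large. Scaling by $t$ adds $bs\log t$ to $\Phi$. Thus the entropy plus the growth rate of $\varphi^s$ is positive when $P(s)+s\log t>\e$, and then the Lyapunov dimension is at least $s$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:B}(ii)]
The supercritical parameters form an open interval, possibly empty. Let $I$ be a compact subinterval, and let $\nu$ be the image of $dt|_I\times m$ under $(t,u)\mapsto(t,\pi_t(u))\in\R^{1+d}$. For a finite word $w$, let $Z_w$ be the image under the same map of the vector measure
\[
\mathbf 1_{[w]}(u)\,(1,\pi_t'(u))\,dt\,dm(u).
\]
If $I=[t_-,t_+]$ and $\psi$ is a test function, then
\[
\int\nabla\psi\cdot dZ_w=\int_{[w]}\big(\psi(t_+,\pi_{t_+}(u))-\psi(t_-,\pi_{t_-}(u))\big)\,dm(u).
\]
So $Z_w$ is a normal $1$-current. Let $m_{t,x}$ be the conditional measure of $m$ on $\pi_t^{-1}(x)$. Then $Z_w=\tau_w\nu$, where
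\[
\tau_w(t,x)=\int_{[w]}(1,\pi_t'(v))\,dm_{t,x}(v).
\]

Suppose that $(c,\zeta)\in\R\times\R^d$ is orthogonal to $\tau_w(t,x)$ for every $w$. Then $c+\langle\zeta,\pi_t'(v)\rangle=0$ for $m_{t,x}$-almost every $v$. For $\nu$-almost every $(t,x)$, Theorem \ref{thm:C} shows that this forces $(c,\zeta)=0$. So $\nu$ is carried by the countable union of the sets
\[
U(w^0,\dots,w^d)=\{(t,x):\ \tau_{w^0}(t,x),\dots,\tau_{w^d}(t,x)\text{ span }\R^{1+d}\}.
\]
On such a set $U$ the vectors $\tau_{w^k}$ do not vanish. Hence $\nu|_U\ll|Z_{w^k}|$, and $\vec Z_{w^k}=\tau_{w^k}/|\tau_{w^k}|$ at $\nu$-almost every point of $U$. By Theorem \ref{thm:DR}, each $\nu|_U$ is absolutely continuous, and therefore so is $\nu$. By Fubini's theorem and uniqueness of disintegration, $\mu_t$ is absolutely continuous for almost every $t\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(iii)]
For each pair of rationals $s\in(0,d)$ and $\e>0$, take $b$ and $q$ from Lemma \ref{lem:approx}. The results of Section \ref{sec:count} apply to the iterated system $(f_w^t)_{w\in\Lambda^b}$ with weights $q$. Discard the countably many resulting null sets of parameters.

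If $s<s(t\bT)$, then $P(s)+s\log t>0$, because this function of $s$ is strictly decreasing. So for some $\e$, the corresponding self-affine measure has dimension at least $s$. It is carried by $K_{t\bT,\ba}$. Hence $\dim_HK_{t\bT,\ba}\ge s(t\bT)$, and the reverse inequality always holds.

For the second claim, take $p_j$ proportional to $|\det T_j|$. Then
\[
h-\sum_l\chi_l(t)=\sum_jp_j\log\frac{|\det(tT_j)|}{p_j}=\log\Big(t^d\sum_j|\det T_j|\Big),
\]
and part (ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
It is well known that almost every tuple is Zariski dense; here is the argument. The complex eigenvalues of almost every $T_1$ satisfy no nontrivial multiplicative relation. Then the complex Zariski closure $G$ of the group contains all invertible matrices that are diagonal in an eigenbasis of $T_1$. So the Lie algebra of $G$ contains $T_1$ and $T_2T_1T_2^{-1}$, and is invariant under conjugation by diagonal matrices. For almost every $T_2$, the matrix $T_2T_1T_2^{-1}$ has no zero entry in this basis. The Lie algebra therefore contains every matrix unit, and $G=GL_d(\mathbb C)$.

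Let $\mathcal U$ be the set of invertible tuples with $\max_j\|T_j\|<1$, and let $\mathcal E\subset\mathcal U$ be the set where the conclusion fails. It is a Borel set, since the dimensions and the measure involved are Borel functions of $\bT$. The box dimension lies between $\dim_H$ and the affinity dimension. So Theorem \ref{thm:B}(iii) shows that, for almost every $\bT\in\mathcal U$, we have $t\bT\notin\mathcal E$ for almost every $t\in(0,1)$. By Fubini's theorem, $\mathcal E\cap t\,\mathcal U$ is null for almost every $t$. Letting $t\to1$ completes the proof.
\end{proof}

\section{Further results}\label{sec:further}

\subsection{Projections}

The proof of Theorem \ref{thm:B}(i) determines each $\gamma_l$, and not only their sum. By Theorem \ref{thm:LY}, we obtain the following.

\begin{cor}
In the setting of Theorem \ref{thm:B}, for almost every $t$, every $1\le i\le d$ and almost every $\alpha$, the projection of $\mu_t$ onto $V_i(\alpha)^\perp$ has dimension $\min\{i,s(t\bT,p)\}$.
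\end{cor}

\subsection{Tuples that are not Zariski dense}

For the dimension formula it is enough that the Lyapunov exponents are distinct, provided that the translations are also typical. This covers, for example, triangular systems with distinct exponents.

\begin{prop}
Let the $T_j$ be invertible with $\|T_j\|\le1$, and suppose that the Lyapunov exponents of $(\bT,p)$ are distinct. Then $\dim\mu_t=s(t\bT,p)$ for almost every pair $(\ba,t)$.
\end{prop}

\begin{proof}
Apart from simplicity of the exponents, the proof of Theorem \ref{thm:B}(i) uses Zariski density only in Lemma \ref{lem:general}. For fixed $\omega$, $i$, $w$ and $j\ne k$, the condition $T_w(a_j-a_k)\in Y_i(\omega)$ confines $\ba$ to a hyperplane. By Fubini's theorem, the conclusion of the lemma holds for almost every $\ba$.
\end{proof}

\subsection{Smaller exceptional sets?}

Our conclusions are weaker than those of \cite{SS} in two respects. First, we show only that the exceptional set of $t$ has measure zero. The count in Section \ref{sec:count} uses the fact that an interval of length $e^{-\chi_in}$ has measure $e^{-\chi_in}$, and it does not show that this set has Hausdorff dimension zero. Second, Theorem \ref{thm:DR} is qualitative, so we do not obtain a density in $L^q$ for any $q>1$. We expect both improvements to be true.

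Repeated exponents are also beyond the present method, since the spaces $W_r(t,\omega)$ may then vary continuously with $t$. In particular, we say nothing about self-similar measures in dimensions two and higher.

\end{document}
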